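# Absence of Long-Range Order in Ground States of One-Dimensional Quantum Lattice Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider quantum chains with a conserved charge at zero temperature. Their $U(1)$ symmetry is expected to be unbroken, but the known general arguments assume a bound on the density response at small non-zero wave numbers, and some chains do order.

We prove that long-range order is impossible at every chemical potential at which the thermodynamic compressibility is finite. By concavity of the energy, this covers almost every chemical potential, with no assumption on the spectrum or the ground states. The result holds for spin and fermion chains whose couplings have arbitrary strength and decay with a power larger than three. Translation invariance is not needed. We also exclude Bose–Einstein condensation in the Bose–Hubbard chain, for every repulsion and almost every chemical potential.

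*Keywords:* Mermin–Wagner Theorem, Ground States, Bose–Einstein Condensation, Infrared Divergence

## 1 Introduction

This paper proves a zero-temperature Mermin–Wagner theorem for quantum chains. The method takes one idea from the proof by Dam and Hinrichs [DH22] that the massless Nelson model has no ground state. As there, the only information on a hypothetical ground state comes from a variational inequality for the ground state energy. We therefore need neither uniqueness of ground states nor regularity of response functions.

We first describe the problem informally. Precise definitions are given in Section 2.

Let $H$ be the Hamiltonian of a chain of $L$ sites, and let $N$ be a conserved charge, such as the particle number or a spin component. Let $A_x$ be local operators which change $N$ by a fixed amount. A ground state of $H-\mu N$ has long-range order if the matrix $\langle A_x^*A_y\rangle$ has an eigenvalue of order $L$. Depending on $A_x$, this means Bose–Einstein condensation [PO56], superconducting order or transverse magnetic order. At positive temperature such order is excluded in one and two dimensions [MW66, Hoh67]. Coleman [Col73] proved the analogous statement for the vacuum of a relativistic field in one space dimension. It has long been expected to hold for ground states of chains as well.

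The standard argument is due to Pitaevskii and Stringari [PS91], with lattice versions by Shastry [Sha92] and Momoi [Mom96]. It takes as input a bound on the static susceptibility $\chi(k)$ of the charge at small wave numbers $k\neq0$. An uncertainty relation then gives the order parameter fluctuations of size $1/|k|$, which are not integrable. The limit of $\chi(k)$ as $k\to0$ is customarily identified with the compressibility, but this exchange of limits is an assumption. A bound on $\chi(k)$ is known for reflection positive models, such as the Heisenberg antiferromagnet in zero field [Sha92, Tas20]. Other unconditional results use a spectral gap [LPW81], an exact solution [LSM61] or a small parameter [BFM14]. To our knowledge, no unconditional result covers general chains.

Some exceptions must be allowed. The Heisenberg ferromagnet orders, and Watanabe, Katsura and Lee [WKL24] found ordered chains whose order parameter does not commute with the Hamiltonian. In these examples the compressibility is infinite.

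We prove that this is necessarily so. Let $\Sigma(\mu)$ be the ground state energy per site. Theorem 2.2 excludes long-range order wherever the second difference quotients of $\Sigma$ stay bounded. Since $\Sigma$ is concave, **every chain in our class is free of long-range order at almost every $\mu$**. Theorem 2.1 is a finite-volume version with a logarithmic rate, and Theorem 2.3 improves the rate for translation-invariant chains. Theorem 2.4 treats the Bose–Hubbard chain, whose interactions are unbounded. We do not obtain the power-law decay predicted by Luttinger liquid theory, and we do not treat continuum gases.

The argument of [DH22], which builds on [HH08], has three steps. A variational inequality for the mass shell controls the field momentum on the whole ground state space, however degenerate. This zero-momentum information is carried to small momenta in a cone, where frequency dominates velocity. The resulting infrared singularity contradicts a finite sum rule.

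Our argument resembles this scheme, with the chemical potential in place of the total momentum. Lemma 3.2 controls the total charge on the ground state space, now to second order. The cone is the Lieb–Robinson cone [LR72]. Inside it, the bound on the total charge forces fluctuations of the order parameter on every time scale, and their sum diverges logarithmically. This is Proposition 3.3, the main new step. The function $\chi(k)$ never appears.

Our other tools are of known type. They are the Moreau envelope [Mor65], time averaging combined with locality as in [Has04], and the passage from long-range order to a response to a field, in the spirit of [Gri66, KT94]. Linear light cones for decay exponents above three are due to [CL19, KS20], and truncation of boson numbers is used in propagation bounds such as [KS21]. We prove the versions we need.

## 2 Notation, Model and Main Results

### 2.1 Local Operators

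Let $\Lambda=\mathbb Z/L\mathbb Z$, with distance $|x-y|$. An *interval* is a set of consecutive sites, possibly all of $\Lambda$. We write $I_s$ for the set of sites within distance $s$ of $I$.

The Hilbert space is either a tensor product of finite-dimensional spaces over the sites, or a fermionic Fock space with finitely many modes per site. We denote by $\mathfrak A(I)$ the $*$-algebra of operators supported in $I$, restricted to even operators in the fermionic case. These algebras increase with $I$ and commute for disjoint sets. States $\omega$ may be mixed.

### 2.2 Chains with a Conserved Charge

Let
$$H=\sum_I\Phi(I),\qquad N=\sum_{x\in\Lambda}n_x,$$
where $I$ runs over intervals and $\Phi(I)\in\mathfrak A(I)$, $n_x\in\mathfrak A(\{x\})$ are selfadjoint. This includes open and periodic boundary conditions.

**Hypothesis 1.** There are $\alpha>3$ and $J\ge1$ such that the following holds.

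1. $\|\Phi(I)\|\le J|I|^{-\alpha}$ whenever $|I|\ge2$.
2. $[H,N]=0$.

**Hypothesis 2.** $\|n_x\|\le1$ and $\|\Phi(\{x\})\|\le J$ for all $x$.

An *order parameter* of range $r\in\mathbb N$ and charge $q\ne0$ is a family $A_x\in\mathfrak A(\{x\}_r)$ with $\|A_x\|\le1$ and $[N,A_x]=qA_x$. We write $A(f)=\sum_xf(x)A_x$ and define
$$\Theta_L(\omega)=\sup\Big\{L^{-2}\,\omega\big(A(f)^*A(f)\big):\ \sum_x|f(x)|^2\le L\Big\}.\tag{2.1}$$
Thus $L\Theta_L(\omega)$ is the largest eigenvalue of the matrix $\omega(A_x^*A_y)$. It detects uniform, modulated and irregular order alike, and $\Theta_L(\omega)\ge L^{-1}\sum_x|\omega(A_x)|^2$.

The ground state energy per site,
$$\Sigma_L(\mu)=L^{-1}\inf\sigma(H-\mu N),$$
is concave in $\mu$. For a concave function $\Sigma$ we set
$$\Delta_\eta\Sigma(\mu)=2\Sigma(\mu)-\Sigma(\mu+\eta)-\Sigma(\mu-\eta)\ge0 .$$
We say that $\Sigma$ has *finite compressibility* at $\mu$ if
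$$\limsup_{\eta\to0}\eta^{-2}\Delta_\eta\Sigma(\mu)<\infty .\tag{2.2}$$
Monotone functions are differentiable almost everywhere, so (2.2) holds for almost every $\mu$.

**Theorem 2.1.** Assume Hypotheses 1 and 2, and let $L\ge2$. There is $C$, depending only on $\alpha,J,r,q$, such that the following holds.

1. Let $|\mu|\le J$, $\chi\ge1$ and $\varepsilon\in[1/L,1/2]$, and assume
$$\Delta_\eta\Sigma_L(\mu)\le\chi\eta^2+\varepsilon\qquad\text{for all }\eta\in\mathbb R.\tag{2.3}$$
Then every state with $\omega(H-\mu N)\le L(\Sigma_L(\mu)+\varepsilon)$ satisfies
$$\Theta_L(\omega)\le\frac{C\chi}{\log(1/\varepsilon)}.$$
2. Let $s>0$. Outside a set of $\mu\in[-J,J]$ of Lebesgue measure at most $C/s$, all ground states of $H-\mu N$ satisfy $\Theta_L(\omega)\le s/\log L$.

Our main result concerns the thermodynamic limit.

**Theorem 2.2.** Consider chains and order parameters with $L\to\infty$, satisfying Hypotheses 1 and 2 with fixed $\alpha,J,r,q$. Assume $\Sigma_L\to\Sigma$ pointwise. If $\Sigma$ has finite compressibility at $\mu$, then
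$$L^{-1}\omega_L(H-\mu N)\to\Sigma(\mu)\quad\Longrightarrow\quad\Theta_L(\omega_L)\to0.\tag{2.4}$$
In particular, (2.4) holds for all $\mu$ outside a null set which depends only on $\Sigma$.

Convergence of $\Sigma_L$ is standard for translation-invariant and periodic couplings. It holds almost surely for ergodic ones.

Next, consider a translation-invariant spin chain on $\mathbb Z$ which obeys the bounds of Hypotheses 1 and 2, and in which each $\Phi(I)$ commutes with $\sum_{x\in I}n_x$. A state $\omega$ is a ground state at $\mu$ if $\omega(B^*[H-\mu N,B])\ge0$ for all local $B$. Let $A_x$ be the translates of a local operator of charge $q\neq0$ and norm at most one. On an interval of $L$ sites, define $\Theta_L(\omega)$ using those $A_x$ which are supported in it.

**Theorem 2.3.** Assume that the energy density $\Sigma$ of this chain has finite compressibility at $\mu$. Then there are $C,c>0$ such that, for every ground state $\omega$ at $\mu$ and every interval of length $L\ge3$,
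$$\Theta_L(\omega)\le C\exp\big(-c(\log\log L)^2\big).$$
Further, every periodic ground state at $\mu$ is invariant under the symmetry generated by $N$.

### 2.3 The Bose–Hubbard Chain

On the bosonic Fock space over $\ell^2(\Lambda)$, let $n_x=b_x^*b_x$ and
$$H=\sum_x\Big(-t_xb_x^*b_{x+1}-\overline{t_x}\,b_{x+1}^*b_x+\frac U2n_x(n_x-1)+v_xn_x\Big).\tag{2.5}$$
Here $|t_x|\le1$ and $v_x\in[-V,V]$, and the constants $U>0$ and $V$ do not depend on $L$. Define $\Theta_L$ by (2.1) with $A_x=b_x$. It is the condensate density.

**Theorem 2.4.** Assume $\Sigma_L\to\Sigma$ pointwise for (2.5). Then (2.4) holds at every $\mu$ at which $\Sigma$ has finite compressibility, and hence at almost every $\mu$.

**Example 2.5.** Up to normalization of $n_x$ and $A_x$, Theorem 2.2 covers the following cases.

- Spin chains and ladders of any spin, invariant under rotations about the third axis, with arbitrary frustration. Here $\mu$ is the magnetic field, and $A_x$ can be $S_x^+$ or $S_x^+S_{x+1}^+$.
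- Hubbard chains and ladders with interactions of either sign, with $A_x$ any local pair operator.

The null set cannot be omitted. The spin-$\frac12$ ferromagnet $H=-\sum_x\mathbf S_x\cdot\mathbf S_{x+1}$ has $\Sigma(\mu)=-\frac14-\frac12|\mu|$, and at $\mu=0$ it has a ground state polarized along the first axis. For $\alpha<3$, ordered phases are predicted [MGG17].

## 3 Ground States in a Symmetry Breaking Field

In this section we bound the energy which a chain can gain from a small field coupled to the order parameter. We assume only Hypothesis 1. Constants $C$ depend only on $\alpha$ and $q$.

We need the following light cone estimate, which is proved in Appendix A. It places no restriction on the one-site terms.

**Lemma 3.1.** There are $v\ge1$, $\delta\in(0,1)$ and $C$, depending only on $\alpha$, with the following property. Let $K=\sum_I\Phi(I)$ satisfy Hypothesis 1 (1), and set $\tau_t(B)=e^{itK}Be^{-itK}$. Let $I,I'$ be intervals at distance $d\ge\max\{vJ|t|,|I|\}$. Then
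$$\|[\tau_t(B),B']\|\le C(1+J|t|)\,d^{-1-\delta}\,\|B\|\|B'\|\qquad\text{for }B\in\mathfrak A(I),\ B'\in\mathfrak A(I').$$

The next lemma is our counterpart of the ground state momentum estimate in [DH22]. After a suitable shift of the chemical potential, it controls the charge on the entire ground state space.

**Lemma 3.2.** Let $G$ be selfadjoint, $\rho\in\mathbb R$ and $\chi>0$. Let $\eta_*$ minimize
$$F(\eta)=\inf\sigma(G-\eta N)+L(\rho\eta+2\chi\eta^2),$$
and set $K=G-\eta_*N$. Then every normalized ground state $\psi$ of $K$ satisfies $\langle\psi,N\psi\rangle=L(\rho+4\chi\eta_*)$ and, for all selfadjoint $B$,
$$|\langle\psi,[N,B]\psi\rangle|^2\le4\chi L\,\langle\psi,[B,[K,B]]\psi\rangle.\tag{3.1}$$

*Proof.* A minimizer exists because $N$ is bounded. Set $E=\inf\sigma(K)$ and $\widetilde N=N-L(\rho+4\chi\eta_*)$. The inequality $F(\eta_*+s)\ge F(\eta_*)$ says
$$s\widetilde N\le K-E+2\chi Ls^2\qquad\text{for all }s\in\mathbb R.$$
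Taking the expectation in a unit vector $\varphi$ and optimizing over $s$ gives
$$\langle\varphi,\widetilde N\varphi\rangle^2\le8\chi L\,\langle\varphi,(K-E)\varphi\rangle.$$
The choice $\varphi=\psi$ proves the first claim. For $\varphi=e^{iuB}\psi$, the two expectations are $u\langle\psi,i[N,B]\psi\rangle+O(u^2)$ and $\frac12u^2\langle\psi,[B,[K,B]]\psi\rangle+O(u^3)$. Letting $u\to0$ proves (3.1). ∎

For the rest of the section, fix an order parameter of range $r$, with $L>2r+1$. Fix also $f$ and $h\in(0,\frac12]$ such that
$$\sum_x|f(x)|^2\le L,\qquad h\le r^{-8},\qquad h\,(2r+1)^\alpha\max_x|f(x)|\le1.\tag{3.2}$$
Write $f(x)A_x=X_x+iY_x$ with $X_x,Y_x$ selfadjoint, and set $X=\sum_xX_x$, $Y=\sum_xY_x$. Then $\|X_x\|,\|Y_x\|\le|f(x)|$, so $\|X\|\le L$. Further,
$$i[N,X]=-qY,\qquad i[N,Y]=qX.\tag{3.3}$$

**Proposition 3.3.** Apply Lemma 3.2 to $G=H-\mu N-hX$, and let $\psi$ be a normalized ground state of $K$. Set
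$$m=L^{-1}|\langle\psi,X\psi\rangle|,\qquad S=L^{-1}\sum_x\|Y_x\psi\|^2\le1.$$
Then
$$m\le C\left(\frac{\chi J\,(S+h^{\delta/8})}{\log(1/h)}\right)^{1/2}+CJh^{1/2}.\tag{3.4}$$

*Proof.* Write $\langle\,\cdot\,\rangle$ for the expectation in $\psi$, and set $E=\inf\sigma(K)$. Let $\tau_t$ be the dynamics of $K$. For $T\in[h^{-1/8},h^{-1/4}]$ define
$$B^T=\frac1T\int_0^T\tau_t(B)\,dt.$$
We will apply (3.1) to $Y^T$ and integrate over $T$.

*Step 1: Locality.* By (3.2), we have $T\ge r$, and $K$ satisfies Hypothesis 1 (1) with $2J$ in place of $J$. Let
$$c_{xy}=\sup_{|t|\le T}\|[\tau_t(Y_x),Y_y]\|\le2|f(x)||f(y)|,$$
and let $R=C_1JT$ with $C_1$ sufficiently large. For $|x-y|>R$, Lemma 3.1 gives $c_{xy}\le CJT|x-y|^{-1-\delta}|f(x)||f(y)|$. Using $2|f(x)||f(y)|\le|f(x)|^2+|f(y)|^2$, we obtain
$$\sum_{|x-y|>R}c_{xy}\le CLJT^{1-\delta},\qquad\sum_{x,y}c_{xy}\le CLJT.\tag{3.5}$$

*Step 2: The left side of (3.1).* Since $[H,N]=0$, (3.3) gives $i[K,N]=-hqY$. As $\psi$ is stationary,
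$$\langle i[N,\tau_t(Y)]\rangle=\langle i[\tau_{-t}(N),Y]\rangle=q\langle X\rangle+hq\int_0^t\langle i[\tau_{-u}(Y),Y]\rangle\,du.$$
For $0\le t\le T$, the integral is at most $CLJT^2$ in absolute value, by (3.5). Since $hT^2\le h^{1/2}$, averaging over $t$ yields
$$|\langle[N,Y^T]\rangle|\ge|q|L\,(m-CJh^{1/2})_+.\tag{3.6}$$

*Step 3: The right side of (3.1).* Define
$$D_{xy}(T)=\langle[Y_x^T,[K,Y_y^T]]\rangle=2\operatorname{Re}\langle Y_x^T\psi,(K-E)Y_y^T\psi\rangle.$$
The second expression shows $|D_{xy}|\le\frac12(D_{xx}+D_{yy})$. The first expression and the identity $i[K,Y_y^T]=T^{-1}(\tau_T(Y_y)-Y_y)$ show $|D_{xy}|\le2c_{xy}/T$. We use the former bound for $|x-y|\le R$ and the latter for $|x-y|>R$. By (3.5),
$$\langle[Y^T,[K,Y^T]]\rangle=\sum_{x,y}D_{xy}(T)\le CJT\sum_xD_{xx}(T)+CLJT^{-\delta}.\tag{3.7}$$

*Step 4: The sum rule.* Let $\nu_x$ be the spectral measure of $K-E$ in the vector $Y_x\psi$. Then
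$$D_{xx}(T)=2\int_{(0,\infty)}\lambda\,\frac{4\sin^2(T\lambda/2)}{(T\lambda)^2}\,d\nu_x(\lambda).$$
Since $\int_0^\infty4s^{-2}\sin^2(s/2)\,ds=\pi$, this implies
$$\int_0^\infty D_{xx}(T)\,dT\le2\pi\|Y_x\psi\|^2.\tag{3.8}$$
Inserting (3.6) and (3.7) into (3.1) and dividing by $L^2T$, we find
$$\frac{(m-CJh^{1/2})_+^2}{T}\le C\chi J\Big(\frac1L\sum_xD_{xx}(T)+T^{-1-\delta}\Big).$$
Now integrate over $T\in[h^{-1/8},h^{-1/4}]$. The integral of $1/T$ equals $\frac18\log(1/h)$. By (3.8), the integral of the right side is at most $C\chi J(S+h^{\delta/8})$. This proves (3.4). ∎

We now undo the shift of the chemical potential.

**Proposition 3.4.**

1. Assume that $\Sigma_0,\rho\in\mathbb R$ and $\chi>0$ satisfy
$$H-(\mu+\eta)N\ge L(\Sigma_0-\rho\eta-\chi\eta^2)\qquad\text{for all }\eta\in\mathbb R.\tag{3.9}$$
Then, with $\eta_*$ and $m$ as above,
$$\inf\sigma(H-\mu N-hX)\ge L(\Sigma_0+\chi\eta_*^2-hm).\tag{3.10}$$
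2. Assume (2.3), and let $-\rho$ be a supergradient of $\Sigma_L$ at $\mu$. Then (3.9) holds with $\Sigma_0=\Sigma_L(\mu)-\varepsilon$. Further, with $W=L^{-1}(H-\mu N)-\Sigma_L(\mu)\ge0$,
$$\pm\frac XL\le a+\frac Wh,\qquad a=C\Big(\frac{\chi J}{\log(1/h)}\Big)^{1/2}+CJh^{1/2}+\frac\varepsilon h.\tag{3.11}$$

*Proof.* The left side of (3.10) is $F(0)$, and
$$F(0)\ge F(\eta_*)=\langle H-(\mu+\eta_*)N\rangle-h\langle X\rangle+L(\rho\eta_*+2\chi\eta_*^2).$$
Together with (3.9), this proves (1).

For (2), insert $\Sigma_L(\mu-\eta)\le\Sigma_L(\mu)+\rho\eta$ into (2.3). This gives (3.9). Then (3.11) follows from (3.10) and (3.4), applied to $f$ and $-f$. ∎

## 4 Proof of Absence of Long-Range Order

The bound (3.11) is linear in $X$, whereas $\Theta_L$ is quadratic. To pass from one to the other, we measure $X$ with low precision, which costs little energy.

**Lemma 4.1.** Let $X$ and $W\ge0$ be selfadjoint, possibly unbounded, and set $Z=X/L$. Assume $\pm Z\le a+W/h$ as forms, with $a\ge0$ and $h>0$. Let $\gamma$ be the centred Gaussian measure of variance $1/(4L)$, and set $\widetilde W=\int e^{isX}We^{-isX}d\gamma(s)$. If $\omega(|Z|)$ and $\omega(\widetilde W)$ are finite, then
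$$\omega\big(\min\{Z^2,|Z|\}\big)\le a^2+2L^{-1/2}\big(a+\omega(|Z|)\big)+\frac2h\,\omega(\widetilde W).$$

*Proof.* Let $Q_y=(L/2\pi)^{1/4}\exp(-L(Z-y)^2/4)$ for $y\in\mathbb R$. Gaussian integration gives
$$\int Q_y^2\,dy=1,\qquad\int|y-Z|\,Q_y^2\,dy\le L^{-1/2},\qquad\int Q_yWQ_y\,dy=\widetilde W.$$
For unbounded $W$, the last identity follows by monotone approximation.

Let $\theta(y)=\max\{-1,\min\{y,1\}\}$. Then $\theta(y)Z\le a|\theta(y)|+W/h$. Multiply by $Q_y$ on both sides, apply $\omega$ and integrate over $y$. Since $\theta$ has Lipschitz constant one,
$$\omega(Z\theta(Z))\le a\,\omega(|\theta(Z)|)+L^{-1/2}\big(a+\omega(|Z|)\big)+h^{-1}\omega(\widetilde W).$$
The claim follows from $z\theta(z)=\min\{z^2,|z|\}$ and $2a|\theta(z)|\le a^2+z\theta(z)$. ∎

We will also use that, if $\|A_x\|\le1$ and $\Theta_L(\omega)>0$, a maximizer $f$ in (2.1) satisfies
$$\max_x|f(x)|\le\Theta_L(\omega)^{-1/2}.\tag{4.1}$$
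This follows from the eigenvalue equation $L\Theta_L(\omega)f(x)=\omega(A_x^*A(f))$ and the Cauchy–Schwarz inequality.

**Proof of Theorem 2.1.** Constants may now also depend on $J$ and $r$.

(1) Set $h=\varepsilon^{1/4}$. Since $\Theta_L\le1$, we may assume that $\varepsilon$ is so small that $h\le\min\{\frac12,r^{-8}\}$ and $L>2r+1$. We may also assume $\Theta_L(\omega)\ge h^2(2r+1)^{2\alpha}$, since otherwise the claim holds. By (4.1), a maximizer $f$ then satisfies (3.2). Hence (3.11) holds, with $a^2\le C\chi/\log(1/\varepsilon)$.

Hypotheses 1 and 2 give $\|[X,W]\|\le CL^{-1}\sum_x|f(x)|\le C$. Therefore
$$\omega(\widetilde W)\le\varepsilon+CL^{-1/2}\le C\varepsilon^{1/2}.$$
As $\|Z\|\le1$, Lemma 4.1 yields
$$L^{-2}\omega(X^2)\le a^2+2\varepsilon^{1/2}(a+1)+C\varepsilon^{1/4}\le\frac{C\chi}{\log(1/\varepsilon)}.$$
Replacing $f$ by $-if$ gives the same bound for $Y$. We conclude using $A(f)^*A(f)\le2X^2+2Y^2$.

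(2) The function $\Sigma_L$ is concave with Lipschitz constant at most one. Thus $\nu=-\Sigma_L''$ is a positive measure of mass at most two. For $\eta>0$,
$$\Delta_\eta\Sigma_L(\mu)=\int(\eta-|u-\mu|)_+\,d\nu(u)\le\eta\,\nu\big((\mu-\eta,\mu+\eta)\big).$$
So $\chi_L(\mu)=\sup_{\eta>0}\eta^{-2}\Delta_\eta\Sigma_L(\mu)$ is at most twice the Hardy–Littlewood maximal function of $\nu$. By the weak type inequality, the set $\{\chi_L>\lambda\}$ has measure at most $12/\lambda$.

Part (1) with $\varepsilon=1/L$ gives $\Theta_L\le C\max\{1,\chi_L(\mu)\}/\log L$ for ground states. This proves the claim for $s\ge C$. For smaller $s$ it is trivial after enlarging the constant. ∎

**Proof of Theorem 2.2.** Enlarge $J$ so that $|\mu|\le J$. By (2.2), there is $\chi\ge2$ with $\Delta_\eta\Sigma(\mu)\le\chi\eta^2$ for $|\eta|\le1$. For $|\eta|\ge1$, the Lipschitz bound gives $\Delta_\eta\Sigma_L(\mu)\le2\eta^2$. Hence (2.3) holds whenever
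$$\varepsilon\ge4\sup_{[\mu-1,\mu+1]}|\Sigma_L-\Sigma|.\tag{4.2}$$
Pointwise convergence of concave functions is locally uniform. We can therefore apply Theorem 2.1 (1) with a sequence $\varepsilon_L\to0$. ∎

The constants in Section 3 do not depend on the range $r$. For translation-invariant chains, this allows us to iterate the estimate.

**Proof of Theorem 2.3.** We use open boundary conditions, and constants may depend on the chain, on $\mu$ and on $A$. The terms of $H$ which cross a given bond have total norm at most $C$. Thus $L\Sigma_L$ is additive in $L$ up to a bounded error, and $|\Sigma_L-\Sigma|\le C/L$. By (4.2), condition (2.3) holds with fixed $\chi$ and $\varepsilon=C/L$.

*Step 1: A recursion.* On a chain of length $L$, let $\Pi$ be the spectral projection of $W$ onto $[0,L^{-1/2}]$. It commutes with $N$. Define
$$u(L)=\sup_{|f|\le1}L^{-1}\|\Pi A(f)\Pi\|\le1.$$
Fix an integer $M\ge\max\{32,8\alpha\}$. We claim
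$$u(\ell^M)\le C(\log\ell)^{-1/2}u(\ell)+C\ell^{-1/4}\qquad\text{for }\ell\ge3.\tag{4.3}$$

Let $L=\ell^M$, and divide the chain into blocks of length $\ell$. Let $W_j$ and $\Pi_j$ be the operators of the $j$-th block. For $|f|\le1$, let $B_j$ be the sum of those terms of $A(f)$ which are supported in that block. We have
$$\frac\ell L\sum_jW_j\le W+\frac C\ell,\qquad1-\Pi_j\le\ell^{1/2}W_j.$$
So for a unit vector $\varphi\in\operatorname{Ran}\Pi$, the average of $\|(1-\Pi_j)\varphi\|^2$ over $j$ is at most $C\ell^{-1/2}$. Consequently,
$$\Big|\langle\varphi,A(f)\varphi\rangle-\sum_j\langle\varphi,\Pi_jB_j\Pi_j\varphi\rangle\Big|\le CL\ell^{-1/4}.$$

If $u(\ell)=0$, the sum vanishes. Otherwise set $A_x'=\Pi_jB_j\Pi_j/(\ell u(\ell))$ for $x$ in the $j$-th block. This is an order parameter of range $\ell$ and charge $q$, and $\sum_j\Pi_jB_j\Pi_j=u(\ell)\sum_xA_x'$. By the choice of $M$, (3.2) holds for $h=L^{-1/4}$ and constant coefficients of modulus one. Hence (3.11) gives
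$$\Big|\sum_x\langle\varphi,A'_x\varphi\rangle\Big|\le CL(\log L)^{-1/2}.$$
The norm of an operator is at most twice its numerical radius, so (4.3) follows.

For $L_k=3^{M^k}$, (4.3) gives $u(L_{k+1})\le CM^{-k/2}u(L_k)+CL_k^{-1/4}$. By induction, $u(L_k)\le Ce^{-k^2/2}$.

*Step 2: Ground states.* Let $\omega$ be a ground state of the infinite chain, and consider a block of length $\ell$. Let $\varphi_0$ be a ground state of the block, and let $(e_i)$ be an orthonormal basis of its Hilbert space. Summing the ground state condition over $B=|\varphi_0\rangle\langle e_i|$ gives $\ell\,\omega(W_j)\le C$. Hence $\omega(1-\Pi_j)\le C\ell^{-1/2}$. For two disjoint blocks, inserting $\Pi_i\Pi_j$ on both sides of $B_i^*B_j$ therefore gives
$$|\omega(B_i^*B_j)|\le\ell^2\big(u(\ell)^2+C\ell^{-1/4}\big).$$

Given a large $L$, choose the largest $k$ with $\ell=L_k\le\sqrt L$. Divide the interval into blocks of length $\ell$ and a shorter remainder. The diagonal terms, the remainder and the terms crossing block boundaries contribute at most $CL^2/\ell$. Thus
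$$L^{-2}\omega(A(f)^*A(f))\le u(\ell)^2+C\ell^{-1/4}\qquad\text{for }|f|\le1.$$
By (4.1), the right side bounds $\Theta_L(\omega)^2$. Since $k\ge c\log\log L$, the stated estimate follows.

If $\omega$ is periodic, then $L^{-1}\sum_x|\omega(A_x)|^2\le\Theta_L(\omega)\to0$ forces $\omega(A_x)=0$. Every local operator is a finite sum of local operators of definite charge, so $\omega$ is invariant. ∎

For the Bose–Hubbard chain, we restrict the occupation numbers to at most $n$. This makes $J$ of order $n$. The error is so small that $\log(1/h)$ can be taken of order $n\log n$, which suffices in (3.4).

**Proof of Theorem 2.4.** Constants may depend on $U,V,\mu$ and $\Sigma$, but not on $L$, $n$ or $f$. For all $\mu'\in\mathbb R$ we have
$$H-\mu'N\ge\frac U4\sum_xn_x^2-CL(1+\mu'^2),\qquad\Sigma_L(\mu')\le0.\tag{4.4}$$
Hence $\Delta_\eta\Sigma_L(\mu)\le C\eta^2$ for $|\eta|\ge1$. As in the proof of Theorem 2.2, (2.3) holds with a fixed $\chi\ge1$ and $\varepsilon=\varepsilon_L\to0$. So (3.9) holds with $\Sigma_0=\Sigma_L(\mu)-\varepsilon_L$. The corresponding $\rho$ is bounded uniformly in $L$, by (4.4) and concavity.

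*Step 1: The linear bound.* Let $|f|\le1$, and set
$$X=\tfrac12\sum_x\big(f(x)b_x+\overline{f(x)}\,b_x^*\big),\qquad G=H-\mu N-hX,\qquad h=(n!)^{-1/4},$$
where $n$ is large. Let $G^{(n)}$ be the compression of $G$ to the subspace on which all $n_x\le n$. By Lemma B.1,
$$\inf\sigma(G^{(n)})\le\inf\sigma(G)+LC^nh^2.\tag{4.5}$$

The compressed chain satisfies Hypothesis 1 with $\alpha=4$ and $J=32n$, and it inherits (3.9). The compressions of $b_x/\sqrt n$ form an order parameter of range one and charge $-1$. In terms of this order parameter, the field has strength $h'=\sqrt n\,h$, and (3.2) holds for large $n$. By (3.10),
$$\inf\sigma(G^{(n)})\ge L\big(\Sigma_L(\mu)-\varepsilon_L+\chi\eta_*^2-h'm\big).\tag{4.6}$$

Testing $G$ with a ground state of $H-\mu N$ of definite particle number gives $\inf\sigma(G)\le L\Sigma_L(\mu)$. Since $m\le1$, (4.5) and (4.6) imply $|\eta_*|\le C$. Lemma 3.2 then gives $\langle\psi,N\psi\rangle\le CL$, and so
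$$S\le\frac1{nL}\sum_x\langle\psi,(n_x+1)\psi\rangle\le\frac Cn.$$
For large $n$ we have $\log(1/h')\ge\frac18n\log n$. Hence (3.4) yields $m\le C(n\log n)^{-1/2}$. Combining this with (4.5) and (4.6), for $f$ and $-f$, we obtain on the full Fock space
$$\pm\frac XL\le a+\frac Wh,\qquad a=\frac C{\sqrt{\log n}}+C^nh+\frac{\varepsilon_L}h.\tag{4.7}$$

*Step 2: The quadratic bound.* Let $\omega_L$ be as in (2.4), so that $\omega_L(W)\to0$. By (4.4), $\omega_L(\sum_xn_x^2)\le CL$ for large $L$. Since $N^2\le L\sum_xn_x^2$ and $X^4\le CL^2(N+1)^2$, we have $\omega_L(Z^4)\le C$.

Conjugation by $e^{isX}$ shifts each $b_x$ by a number of modulus at most $|s|/2$. It therefore changes $W$ by at most $C(|s|+s^4)L^{-1}\sum_x(n_x+1)^2$ in the form sense. Hence $\omega_L(\widetilde W)\to0$.

Apply Lemma 4.1 to (4.7), and let first $L\to\infty$ and then $n\to\infty$. This shows $\omega_L(\min\{Z^2,|Z|\})\to0$ uniformly in $f$. The fourth moment bound then gives $\omega_L(Z^2)\to0$, again uniformly. Using also $-if$, we conclude
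$$\sup_{|f|\le1}L^{-2}\omega_L(A(f)^*A(f))\to0.\tag{4.8}$$

Finally, let $\sum_x|f(x)|^2\le L$ and $M\ge1$. The set $\Gamma=\{|f|>M\}$ has at most $L/M^2$ sites. By the Cauchy–Schwarz inequality,
$$\omega_L\big(A(f1_\Gamma)^*A(f1_\Gamma)\big)\le L\sum_{x\in\Gamma}\omega_L(n_x)\le CL^2/M.$$
Applying (4.8) to $f1_{\Gamma^c}/M$, we find $\limsup_L\Theta_L(\omega_L)\le C/M$. Since $M$ is arbitrary, the theorem follows. ∎

## A Proof of the Light Cone Estimate

We prove Lemma 3.1 by adding interactions scale by scale, an idea taken from [KS20]. By rescaling and reversing time, we may assume $J=1$ and $t\ge0$. Constants depend only on $\alpha$.

Let $\beta$ be an automorphism of $\mathfrak A(\Lambda)$ and $\lambda>0$. Define $w_\lambda(\beta)$ as the least constant such that, for every interval $I$ and $B\in\mathfrak A(I)$, there is a decomposition
$$\beta(B)=\sum_{s\ge0}B_s,\qquad B_s\in\mathfrak A(I_s),\qquad\sum_se^{\lambda s}\|B_s\|\le w_\lambda(\beta)\|B\|.$$
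It is finite, and $w_\lambda(\beta\circ\beta')\le w_\lambda(\beta)w_\lambda(\beta')$.

For $s_0\ge0$, the sum of the terms with $s\le s_0$ has norm at most $(1+w_\lambda(\beta)e^{-\lambda s_0})\|B\|$. Merging these terms into one gives
$$w_{\lambda'}(\beta)\le e^{\lambda's_0}\big(1+2w_\lambda(\beta)e^{-\lambda s_0}\big)\qquad\text{for }0<\lambda'\le\lambda.\tag{A.1}$$

**Lemma A.1.** Let $\beta_t$ be the Heisenberg evolution from time $0$ to time $t$ of a piecewise continuous Hamiltonian $\sum_I\Psi_u(I)$. Assume
$$\sum_{I\ni x,\ |I|\ge2}e^{\lambda|I|}\|\Psi_u(I)\|\le\kappa\qquad\text{for all }x\in\Lambda,\ u\in[0,t].$$
Then $w_\lambda(\beta_t)\le e^{4\kappa t}$.

*Proof.* For $B\in\mathfrak A(I)$, let $B(u)\in\mathfrak A(I)$ be its Heisenberg evolution from time $u$ to time $t$ under the terms contained in $I$. Differentiating $\beta_u(B(u))$ gives
$$\beta_t(B)=B(0)+i\int_0^t\sum_{I'\not\subset I}\beta_u\big([\Psi_u(I'),B(u)]\big)\,du.$$
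An interval $I'$ contributes only if $|I'|\ge2$ and it contains an endpoint of $I$. The commutator then lies in $\mathfrak A(I_{|I'|})$. Hence $w_\lambda(\beta_t)\le1+4\kappa\int_0^tw_\lambda(\beta_u)\,du$, and Gronwall's inequality applies. ∎

Let $\ell_k=2^{k^2}$. Let $K_k$ be the sum of the terms of $K$ with $|I|\le\ell_k$, and let $\tau^k_t$ be its dynamics.

**Lemma A.2.** There are $k_0$ and $\bar v\ge1$ such that
$$w_{1/\ell_k}(\tau_t^k)\le\exp(1+\bar vt/\ell_k)\qquad\text{for all }k\ge k_0,\ t\ge0.$$

*Proof.* We construct a bounded sequence $v_k\ge1$ such that
$$w_{1/\ell_k}(\tau^k_t)\le e\qquad\text{for }t\le\ell_k/v_k.\tag{A.2}$$
By submultiplicativity, this implies $w_{1/\ell_k}(\tau^k_t)\le\exp(1+v_kt/\ell_k)$ for all $t$. For any fixed $k_0\ge1$, Lemma A.1 provides a suitable $v_{k_0}$.

Assume (A.2), and write $\ell=\ell_k$, $\ell'=\ell_{k+1}$ and $p=\ell'/\ell=2^{2k+1}$. For $t\le\ell'/v_k$, (A.1) with $s_0=v_kt+\ell(1+\sqrt p)$ gives
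$$w_{1/\ell'}(\tau^k_t)\le\exp\big(v_kt/\ell'+Cp^{-1/2}\big),\qquad w_{3/\ell'}(\tau_t^k)\le C.\tag{A.3}$$

In the interaction picture, $\tau^{k+1}_t=\beta_t\circ\tau_t^k$, where $\beta_t$ is generated by $\tau^k_u(K_{k+1}-K_k)$. By (A.3), for $\ell<|I|\le\ell'$ we can write $\tau^k_u(\Phi(I))=\sum_s\Phi_{u,s}(I)$ with selfadjoint $\Phi_{u,s}(I)\in\mathfrak A(I_s)$ and
$$\sum_se^{3s/\ell'}\|\Phi_{u,s}(I)\|\le C|I|^{-\alpha}.$$
As the algebra is finite-dimensional, the terms can be chosen piecewise continuous in $u$ after enlarging $C$. We have $|I_s|\le|I|+2s$, and $x\in I_s$ requires $s\ge\operatorname{dist}(x,I)$. So Lemma A.1 applies with $\lambda=1/\ell'$ and
$$\kappa=C\sup_x\sum_{\ell<|I|\le\ell'}|I|^{-\alpha}e^{-\operatorname{dist}(x,I)/\ell'}\le C\ell'\ell^{1-\alpha}.$$
Since $t\le\ell'$, we obtain
$$w_{1/\ell'}(\tau_t^{k+1})\le\exp(v_kt/\ell'+\epsilon_k),\qquad\epsilon_k=C\big(p^{-1/2}+p^2\ell^{3-\alpha}\big).$$
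The sequence $\epsilon_k$ is summable because $\alpha>3$. Choose $k_0$ such that $\epsilon_k\le\frac12$ for $k\ge k_0$. Then $v_{k+1}=v_k/(1-\epsilon_k)$ satisfies (A.2) for $k+1$, and the sequence $v_k$ is bounded. ∎

**Proof of Lemma 3.1.** Set $v=2\bar v$ and $\delta=\frac12\min\{1,\alpha-3\}$, and let $\|B\|=\|B'\|=1$. We may assume $d\ge\ell_{k_0+1}$. Choose $k$ with $\ell_{k+1}\le d<\ell_{k+2}$.

In a decomposition of $\tau^k_t(B)$, the terms with $s<d$ commute with $B'$. By Lemma A.2,
$$\|[\tau^k_t(B),B']\|\le2\exp\Big(1-\frac d{2\ell_k}\Big)\le2\exp(1-4^k)\le Cd^{-2}.$$

It remains to compare $\tau_t$ with $\tau_t^k$. For $Q\in\mathfrak A(I_s)$ we have
$$\|[K-K_k,Q]\|\le2\|Q\|\sum_{n>\ell_k}(|I|+2s+n)n^{-\alpha}\le Cd\,\ell_k^{1-\alpha}e^{s/d}\|Q\|.$$
Further, (A.1) with $s_0=d$ gives $w_{1/d}(\tau^k_u)\le C$ for $u\le t$. Duhamel's formula now yields
$$\|\tau_t(B)-\tau^k_t(B)\|\le\int_0^t\|[K-K_k,\tau^k_u(B)]\|\,du\le Ct\,d\,\ell_k^{1-\alpha}.$$
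Since $\ell_k\ge2^{-4k-4}d$ and $k^2\le\log_2d$, the right side is at most $Ct\,d^{-1-\delta}$. ∎

## B Truncation of Occupation Numbers

**Lemma B.1.** Let $H$ be given by (2.5), with $L\ge3$. Let $G=H-\mu N-hX$ and $G^{(n)}$ be as in the proof of Theorem 2.4, with any $h\in[0,1]$. There are $n_0$ and $C$, depending only on $U,V,\mu$, such that
$$\inf\sigma(G^{(n)})\le\inf\sigma(G)+LC^n(n!)^{-1/2}\qquad\text{for }n\ge n_0.$$

*Proof.* The operator $G$ is selfadjoint on the domain of $N^2$ and has compact resolvent. Let $\varphi$ be a normalized ground state with energy $E$, and define
$$g_n=\max_x\langle\varphi,n_x1_{\{n_x\ge n\}}\varphi\rangle<\infty.$$
We first show $g_n\le C^n/n!$.

Fix $x$ and write $G=e_x(n_x)+R_x+G'$. Here $e_x(n)=\frac U2n(n-1)+(v_x-\mu)n$, the operator $R_x$ contains the terms which change $n_x$, and $G'$ acts on the other sites. Let $P_n=1_{\{n_x=n\}}$.

Take $P_n\varphi$ and replace the state of site $x$ by the empty state. The variational principle for this vector gives $\langle P_n\varphi,(G'-E)P_n\varphi\rangle\ge0$. Since $\langle P_n\varphi,(G-E)\varphi\rangle=0$, it follows that
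$$e_x(n)\|P_n\varphi\|\le\|P_nR_x\varphi\|.$$
For $n\ge2$, distinguishing the cases $n_y<n$ and $n_y\ge n$ shows
$$\|P_nR_x\varphi\|^2\le Cn\sum_{y=x\pm1}\langle\varphi,(P_{n-1}+P_{n+1})(n_y+1)\varphi\rangle\le Cn\,g_{n-1}.$$

Choose $n_0\ge2$ with $e_x(n)\ge Un^2/4$ for $n\ge n_0$. For such $n$ we get $\|P_n\varphi\|^2\le Cn^{-3}g_{n-1}$, and hence
$$g_n\le C\sum_{j\ge n}j^{-2}g_{j-1}\le C_2\,g_{n-1}/n.$$
Enlarge $n_0$ so that $n_0\ge2C_2$. Then $g_1\le n_0+g_{n_0}\le n_0+g_1/2$. Thus $g_1\le2n_0$, and iteration gives $g_n\le C^n/n!$.

Now apply to $\varphi$, at every site, the operation which tests whether $n_x>n$ and empties the site if so. The resulting mixed state is supported where all $n_x\le n$. Its energy is the expectation in $\varphi$ of $G$ after the replacements
$$b_x\mapsto b_x1_{\{n_x\le n\}},\qquad e_x(n_x)\mapsto e_x(n_x)1_{\{n_x\le n\}},$$
and the adjoint replacement for $b_x^*$. For $n\ge n_0$, the on-site energies $e_x$ do not increase. Since $\|b_x1_{\{n_x>n\}}\varphi\|^2\le g_n$ and $\|b_x\varphi\|^2\le g_1$, each hopping or field term changes by at most $Cg_n^{1/2}$. Summing over the sites proves the lemma. ∎
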